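\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\DDDD}{{\mathfrak D}}
\newcommand{\mmmm}{{\mathfrak m}}
\newcommand{\dd}{{\textup d}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\Var}{\mathop{\rm Var}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}

\theoremstyle{plain}
\newtheorem*{mta}{Theorem A}
\newtheorem*{mtb}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
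\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Equilibrium fluctuations and Brownian motion for deterministic anharmonic chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an infinite chain of anharmonic oscillators that starts from a Gibbs measure and evolves by Newton's equations. The interaction is any confining potential with bounded second derivative. We prove that the fluctuation fields of stretch, momentum, and energy have a Gaussian limit on the Euler scale, and that the path of a tagged particle converges under diffusive scaling to a Brownian motion with strictly positive variance. The dynamics contains no noise and no small parameter, and neither ergodicity nor integrability is assumed. As a by-product, we show that the Green--Kubo viscosity and thermal conductivity cannot both be finite. The proof is based on observing the trajectory through a rough Gaussian noise.
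\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\label{s0}
Let $V\in C^2(\R)$, and let $q_x(t)$, $x\in\Z$, be the positions of unit masses with nearest-neighbour interaction~$V$. In terms of the stretches $r_x=q_{x+1}-q_x$ and the momenta $p_x=\dot q_x$, Newton's equations read
\begin{equation}\label{0.1}
\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}),\qquad x\in\Z.
\end{equation}
We fix an inverse temperature $\beta>0$ and a pressure $P\in\R$ and impose one condition.
\begin{itemize}
\item[\bf(H)] {\sl The function $V''$ is bounded, and $V(r)+Pr\ge C^{-1}|r|-C$ for some $C>0$ and all $r\in\R$.}
\end{itemize}
Then~\eqref{0.1} generates a flow preserving the Gibbs measure~$\IP$, under which the pairs $(r_x,p_x)$ are independent with the law
\begin{equation}\label{0.2}
\nu(\dd r,\dd p)=Z^{-1}\exp\bigl\{-\beta\bigl(\tfrac12p^2+V(r)+Pr\bigr)\bigr\}\,\dd r\,\dd p .
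\end{equation}
The initial condition is drawn from~$\IP$, and there is no other randomness. For a general~$V$, it is not known whether the flow is ergodic, or whether it has conserved quantities besides the stretch, the momentum, and the energy $e_x=\frac12p_x^2+V(r_x)$. This is the usual obstacle to deriving macroscopic laws from Hamiltonian dynamics; see~\cite{Sp91} and the recent accounts~\cite{PS,Set}.

\smallskip
We settle two problems for~\eqref{0.1} without removing this obstacle. The first is to show that the equilibrium fluctuations have a limit on the Euler scale and that the limit is Gaussian. The second is to derive Brownian motion for a tagged particle. Let $f_1=r_0-\E\,r_0$, $f_2=p_0$, $f_3=e_0-\E\,e_0$, and let $f_a(t,x)$ be the same quantities at time~$t$ and site~$x$. By a {\it test function\/} we mean a compactly supported function $\varphi:\R\to\R$ of bounded variation. The fluctuation fields are
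\begin{equation}\label{0.3}
\xi_\ell(f;t,\varphi)=\frac1{\sqrt\ell}\sum_{x\in\Z}\varphi(x/\ell)\,f(\ell t,x),\qquad t\ge0.
\end{equation}
At a single time these are sums of independent random variables. The difficulty lies in their joint law at different times.

\begin{mta}
Suppose that~{\rm(H)} holds. Then there is a compactly supported measure $\mmmm=(\mmmm_{ab})$ on~$\R$, with values in the non-negative symmetric $3\times3$ matrices, such that the fields $\xi_\ell(f_a;t,\varphi)$ converge as $\ell\to\infty$, in the sense of finite-dimensional distributions and of covariances, to a centred Gaussian family $\xi_a(t,\varphi)$ with
\begin{equation}\label{0.4}
\E\,\xi_a(t,\varphi)\,\xi_b(s,\psi)=\int_\R\int_\R\varphi(x+vt)\,\psi(x+vs)\,\dd x\,\mmmm_{ab}(\dd v).
\end{equation}
\end{mta}

In other words, the limit is a superposition of independent white noises, each travelling with a constant velocity. The next theorem is our main result.

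\begin{mtb}
Suppose that~{\rm(H)} holds. Then the processes
$$
\ell^{-1/2}\bigl(q_0(\ell t)-q_0(0)\bigr),\qquad t\ge0,
$$
converge in law in $C(\R_+)$, as $\ell\to\infty$, to $\sigma W_t$, where~$W$ is a standard Brownian motion. All moments converge for each~$t$. The variance is $\sigma^2=\int|v|\,\mmmm_{11}(\dd v)$, and
\begin{equation}\label{0.5}
0<\frac{1}{\beta\sqrt{\E\,V''(r_0)}}\le\sigma^2\le\sqrt{\beta^{-1}\Var r_0}.
\end{equation}
\end{mtb}

The two bounds in~\eqref{0.5} agree for the harmonic chain. The momentum and the energy transported through a bond also satisfy an invariance principle, jointly with~$q_0$. In Section~\ref{s2.3}, we use these fluctuation results to prove that the Green--Kubo thermal conductivity of~\eqref{0.1} is infinite whenever the viscosity is finite.

Brownian motion has been derived from deterministic mechanics in several settings. They include a single particle among fixed scatterers~\cite{BS} and hard spheres in a low density limit~\cite{BGS}. For one-dimensional systems with fixed parameters, the equilibrium results known to us rest on an exact solution. They cover the harmonic chain~\cite{MM}, hard points of equal mass~\cite{Har,Spi}, the fluctuation fields of hard rods~\cite{BW}, and recently the Toda lattice~\cite{AN}. For one particle of a different mass among hard points, two-sided bounds on the variance were obtained in~\cite{SS,ST}. For non-integrable chains, Gaussian current fluctuations and diffusion of a tagged particle are predicted by fluctuating hydrodynamics and seen in simulations~\cite{Sp14,MS,RDNS}.

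The linearised Euler equations are known to govern equilibrium fluctuations if one assumes that there are no additional conserved quantities~\cite[Part~I, Section~7.1]{Sp91}, or if one adds a conservative noise to the dynamics~\cite{OX}. The closest unconditional result is due to Doyon~\cite{D1}; see also~\cite{AD}. It establishes a hydrodynamic projection formula and linearised Euler equations for two-point functions, the Euler-scale limit being taken in a generalised sense. Theorem~A shows that the ordinary limit exists and determines the whole limiting law. As far as we know, Theorems~A and~B were not known for any non-integrable chain.

The first step of the proof uses a device from the work of Jak\v si\'c, Nersesyan, Pillet, and Shirikyan~\cite{JNPS} on dissipative PDE's with rough kicks. They study random variables of the form $S(u)+\eta$, where~$\eta$ is so rough that the range of~$S$ lies in its Cameron--Martin space. An estimate for~$S$ in norm then becomes an estimate for laws in total variation. We add such a noise to the {\it record\/} of the trajectory and leave the equation untouched. The reason is as follows. The initial data on the left half-line have an exponentially small influence on the solution in a distant space-time wedge on the right. For $\sigma$-algebras, smallness of the influence is of no use: if~$V'$ is injective, the exact path of one site over a short time determines the whole chain. However, this influence is a small Cameron--Martin vector for a white noise on the wedge. The noisy record of the wedge is therefore almost independent of the left half-line in total variation.

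The noisy records generate a filtration, indexed by {\it space}, for which the dynamics has an exactly finite speed of propagation. In the corresponding martingale decomposition, the time-one map becomes a trigonometric polynomial with values in unitary operators. First-order perturbation theory for that polynomial gives the Euler limit, and the martingale central limit theorem gives the Gaussian law. These later steps adapt known tools: Gordin's martingale approximation~\cite{Gor}, the Fourier analysis of quantum walks~\cite{GJS}, and the averaging behind the quantum Zeno effect~\cite{FP}. Observation noise plays a related regularising role in filtering theory~\cite{TvH}.

Two questions remain open. First, we need a linear light cone, which is why~$V''$ is assumed bounded. Hypothesis~(H) allows non-convex potentials, and it allows any confining polynomial continued quadratically outside an arbitrarily large interval. It excludes the quartic Fermi--Pasta--Ulam potential itself. For polynomial forces the available method gives cones with logarithmic corrections~\cite{MPPT,BCDM}, and these are not sufficient for our proof. Second, we do not compute~$\mmmm$. For a generic chain one expects $\sigma^2=(\beta c)^{-1}$, where~$c$ is the speed of sound. We obtain this value only when two Drude weights vanish; see Section~\ref{s2.3}.

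\smallskip
Section~\ref{s1} states two abstract theorems, on fluctuation fields and on integrated currents. Section~\ref{s2} applies them to chains of oscillators. The filtration is constructed in Section~\ref{s3}, and the abstract theorems are proved in Section~\ref{s4}. The Appendix contains standard locality estimates and the statements of two classical results.

\subsection*{Notation}
We write $\|\cdot\|_\rho$ for the $L^\rho$ norm of a random variable. The norm in~$L^2$, or in another Hilbert space, is~$\|\cdot\|$, and $(\cdot,\cdot)$ is the scalar product. The space $C(\R_+)$ carries the topology of uniform convergence on bounded intervals. The Fourier transform on~$\R$ is $\hat\varphi(\alpha)=\int e^{-i\alpha x}\varphi(x)\,\dd x$. The value of a constant~$C$ may change from line to line.

\section{Main results}
\label{s1}

\subsection{The model}
\label{s1.1}
Let $\Omega=(\R^d)^\Z$, let $\IP=\nu^{\otimes\Z}$ be a product probability measure, and let $(\theta\omega)_x=\omega_{x+1}$. Let $\Phi_t$, $t\in\R$, be a measurable flow that is defined on a $\theta$-invariant set of full measure and commutes with~$\theta$. For a function~$g$ on~$\Omega$, put
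$$
Tg=g\circ\theta,\qquad g(t,x)=g\circ\Phi_t\circ\theta^x .
$$
With $u(\omega)=\omega_0$, the state of site~$x$ at time~$t$ is $u(t,x)$. We denote by~$\E_n$ the conditional expectation given $(\omega_x,|x|\le n)$ and make two assumptions.

\medskip
{\bf(A) Stationarity.} {\sl All moments of~$\nu$ are finite, and~$\Phi_t$ preserves~$\IP$.}

\smallskip
{\bf(B) Linear light cone.} {\sl There are $C,\gamma,v_0>0$ such that
\begin{equation}\label{1.1}
\|u(t,0)-\E_nu(t,0)\|\le Ce^{-\gamma(n-v_0|t|)}\quad\mbox{for $t\in\R$, $n\ge0$}.
\end{equation}}

\begin{definition}\label{d1.1}
An {\it observable\/} is a real function $g=G(\omega_{-a},\dots,\omega_a)$ with $\E\,g=0$, where $|G(z)-G(z')|\le C(1+|z|+|z'|)^C|z-z'|$ for all $z,z'\in\R^{d(2a+1)}$. An observable~$f$ is a {\it conserved density\/} if there is an observable~$j_f$, its {\it current}, such that, for every $t\in\R$, almost surely
\begin{equation}\label{1.2}
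f(t,0)-f=(I-T)\JJ_f(t),\qquad \JJ_f(t):=\int_0^tj_f(s,0)\,\dd s.
\end{equation}
\end{definition}

A real centred function $F\in L^2$ is called {\it quasi-local\/} if $\|F-\E_nF\|$ decays exponentially in~$n$. For such functions we set
\begin{equation}\label{1.3}
\lla F,F'\rra=\sum_{x\in\Z}\E\,(F\,T^xF'),\qquad |F|_*^2=\lla F,F\rra .
\end{equation}
By Lemma~\ref{l5.2}, this is a non-negative form, and $g(t,0)$ is quasi-local for any observable~$g$, locally uniformly in~$t$. The form is unchanged if one argument is shifted by~$T$ or both are composed with~$\Phi_t$. Hence $t\mapsto\lla g(t,0),g\rra$ is continuous and positive definite. It is the Fourier transform of an even measure~$\mu_g$ of mass~$|g|_*^2$, and
\begin{equation}\label{1.4}
\Bigl|\int_0^tg(s,0)\,\dd s\Bigr|_*^2=\int_\R\frac{4\sin^2(zt/2)}{z^2}\,\mu_g(\dd z).
\end{equation}
The {\it Drude weight\/} of~$g$ is
\begin{equation}\label{1.5}
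\DDDD(g)=\mu_g(\{0\})=\lim_{t\to\infty}\frac1{t^2}\Bigl|\int_0^tg(s,0)\,\dd s\Bigr|_*^2\le|g|_*^2 .
\end{equation}

\subsection{Fluctuations on the Euler scale}
\label{s1.2}
For a conserved density~$f$, the field $\xi_\ell(f;t,\varphi)$ is defined by~\eqref{0.3}. Its limit is described by a single self-adjoint operator, which plays the role of the matrix of the linearised Euler equations.

\begin{theorem}\label{t1.2}
Suppose that~{\rm(A)} and~{\rm(B)} hold. Then there are a real Hilbert space, a bounded self-adjoint operator~$A$ in it, and a linear mapping $f\mapsto[f]$ from the conserved densities to that space with the following properties.

{\rm(i)} For any conserved densities $f$ and~$g$,
\begin{gather}
([f],[g])=\lla f,g\rra,\qquad (A[f],[g])=\lla j_f,g\rra,\label{1.6}\\
\|A[f]-[g]\|^2=\DDDD(j_f-g).\label{1.7}
\end{gather}

{\rm(ii)} Any finite collection of the random variables $\xi_\ell(f;t,\varphi)$ converges in law, as $\ell\to\infty$, to a centred Gaussian vector. Its covariances are the limits
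\begin{equation}\label{1.8}
\lim_{\ell\to\infty}\E\,\xi_\ell(f;t,\varphi)\,\xi_\ell(g;s,\psi)=\int_\R\bigl(\varphi(x+tA)[f],\psi(x+sA)[g]\bigr)\,\dd x .
\end{equation}
\end{theorem}

\subsection{Invariance principle for integrated currents}
\label{s1.3}
The quantity $\JJ_f(t)$ is the amount of~$f$ that passes from site~$-1$ to site~$0$ during the time~$t$.

\begin{theorem}\label{t1.3}
Suppose that~{\rm(A)} and~{\rm(B)} hold, and let $f_1,\dots,f_N$ be conserved densities. Then the process $\ell^{-1/2}(\JJ_{f_1}(\ell t),\dots,\JJ_{f_N}(\ell t))$ converges in law in $C(\R_+)^N$ to a centred Brownian motion whose covariance matrix at time~$1$ is
\begin{equation}\label{1.9}
\Sigma_{ab}=\bigl(|A|[f_a],[f_b]\bigr).
\end{equation}
All moments converge for each~$t$.
\end{theorem}

To estimate~\eqref{1.9}, we shall use the inequalities
\begin{equation}\label{1.10}
\bigl(|A|[f],[f]\bigr)\le|f|_*|j_f|_*,\qquad
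\lla j_f,g\rra^2\le\bigl(|A|[f],[f]\bigr)\,|g|_*|j_g|_* .
\end{equation}
The first follows from $\|A[f]\|^2=\DDDD(j_f)\le|j_f|_*^2$. For the second, combine the first with~\eqref{1.6} and the bound $(A[f],[g])^2\le(|A|[f],[f])\,(|A|[g],[g])$.

\section{Applications}
\label{s2}

\subsection{The homogeneous chain}
\label{s2.1}
\begin{proof}[Proof of Theorems A and B]
By Proposition~\ref{p5.1}, system~\eqref{0.1} satisfies~(A) and~(B) with $\omega_x=(r_x,p_x)$. Put $\varsigma=-V'(r_0)-P$. Integration by parts in~\eqref{0.2} gives
\begin{equation}\label{2.1}
\E\,\varsigma=0,\quad \E\,\varsigma^2=\beta^{-1}\E\,V''(r_0),\quad \E\,\varsigma f_1=-\beta^{-1},\quad \E\,\varsigma f_3=\beta^{-1}P .
\end{equation}
In particular, $\varsigma\ne0$, so that $\E\,V''(r_0)>0$. By~\eqref{0.1}, the functions $f_1,f_2,f_3$ are conserved densities with the currents
\begin{equation}\label{2.2}
j_1=-p_0,\qquad j_2=T^{-1}\varsigma,\qquad j_3=p_0\,(T^{-1}\varsigma+P).
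\end{equation}
Theorem~A is part~(ii) of Theorem~\ref{t1.2}, with~$\mmmm_{ab}$ equal to the spectral measure of~$A$ for the vectors $[f_a]$ and~$[f_b]$. Since $q_0(t)-q_0(0)=-\JJ_{f_1}(t)$, Theorem~\ref{t1.3} gives the convergence in Theorem~B, with $\sigma^2=(|A|[f_1],[f_1])$. Finally,
\begin{gather*}
|f_1|_*^2=\Var r_0,\qquad |j_2|_*^2=\beta^{-1}\E\,V''(r_0),\\
|j_1|_*^2=|f_2|_*^2=-\lla j_1,f_2\rra=\beta^{-1}.
\end{gather*}
Thus~\eqref{0.5} is~\eqref{1.10} with $f=f_1$ and $g=f_2$.
\end{proof}

\subsection{Random masses and vector displacements}
\label{s2.2}
Now let $q_x\in\R^N$, and let the masses~$m_x$ be i.i.d.\;random variables with values in a compact subset of $(0,\infty)$. The equations become
\begin{equation}\label{2.3}
\dot r_x=\frac{p_{x+1}}{m_{x+1}}-\frac{p_x}{m_x},\qquad \dot p_x=\nabla V(r_x)-\nabla V(r_{x-1}).
\end{equation}
We assume that $V\in C^2(\R^N)$ has a bounded Hessian and that $V(r)+P\cdot r\ge C^{-1}|r|-C$, where $P\in\R^N$. Given the masses, the pairs $(r_x,p_x)$ are independent, with densities proportional to $\exp\{-\beta(|p|^2/2m_x+V(r)+P\cdot r)\}$.

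\begin{theorem}\label{t2.1}
Under the joint law of the masses and the initial data, the process $\ell^{-1/2}(q_0(\ell t)-q_0(0))$ converges in law to a Brownian motion in~$\R^N$. Its covariance matrix~$\Sigma$ is non-degenerate: for any unit vector $z\in\R^N$,
$$
z\cdot\Sigma z\ge\beta^{-1}\bigl(\E\,m_0\;\E\,\partial_z^2V(r_0)\bigr)^{-1/2}.
$$
\end{theorem}

\begin{proof}
By Proposition~\ref{p5.1}, Conditions~(A) and~(B) hold with $\omega_x=(r_x,p_x,m_x^{-1})$. The functions $f=z\cdot(r_0-\E\,r_0)$ and $g=z\cdot p_0$ are conserved densities, with $j_f=-z\cdot p_0/m_0$ and $j_g=-z\cdot(\nabla V(r_{-1})+P)$. Theorem~\ref{t1.3} gives the convergence. The lower bound follows from~\eqref{1.10}, because $\lla j_f,g\rra=-\beta^{-1}$, $|g|_*^2=\beta^{-1}\E\,m_0$, and $|j_g|_*^2=\beta^{-1}\E\,\partial_z^2V(r_0)$.
\end{proof}

\subsection{Sound waves and Green--Kubo coefficients}
\label{s2.3}
We return to~\eqref{0.1}. Let $\varpi=af_1+bf_3$ be the orthogonal projection of~$\varsigma$ onto the span of~$f_1$ and~$f_3$ in~$L^2(\nu)$. By~\eqref{2.1}, it is non-zero, and $\E\,\varpi^2=\E\,\varsigma\varpi=\beta^{-1}(bP-a)$. The speed of sound is $c=\sqrt{bP-a}>0$. The subtracted stress and the heat current are
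$$
g_1=j_2-\varpi,\qquad g_2=j_3-Pf_2=p_0\,T^{-1}\varsigma .
$$
If $\DDDD(g_1)=\DDDD(g_2)=0$, then~\eqref{1.7} gives the classical linearised Euler system
\begin{equation}\label{2.4}
A[f_1]=-[f_2],\qquad A[f_2]=[\varpi],\qquad A[f_3]=P[f_2].
\end{equation}
In this case $A[\varpi]=c^2[f_2]$ and $A^3[f_1]=c^2A[f_1]$. Hence~$\mmmm_{11}$ is carried by $\{0,\pm c\}$, and $\sigma^2=c^{-1}\|A[f_1]\|^2=(\beta c)^{-1}$.

Up to powers of~$\beta$, the Green--Kubo viscosity and thermal conductivity are the limits as $\lambda\downarrow0$ of $K_1(\lambda)$ and~$K_2(\lambda)$, where
$$
K_i(\lambda)=\int_0^\infty e^{-\lambda t}\lla g_i(t,0),g_i\rra\,\dd t=\int_\R\frac{\lambda}{\lambda^2+z^2}\,\mu_{g_i}(\dd z).
$$
Note that $\lambda K_i(\lambda)\to\DDDD(g_i)$. The conductivity is expected to be infinite~\cite{LLP,Sp14}.

\begin{theorem}\label{t2.2}
Suppose that~{\rm(H)} holds. As $\lambda\downarrow0$, either $\lambda K_1(\lambda)$ has a positive limit, or $K_2(\lambda)\to+\infty$. In particular, $K_1(\lambda)+K_2(\lambda)\to+\infty$.
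\end{theorem}

The proof tests the heat current against the square of a sound wave. Lower bounds through quadratic, almost conserved quantities go back to Prosen~\cite{Pro}. Doyon~\cite{D2} used them to obtain superdiffusion under clustering assumptions.

\begin{proof}
Assume that $\DDDD(g_1)=0$ and that $K_2(\lambda)$ is bounded along a sequence $\lambda\to0$. Then $\DDDD(g_2)=0$, and~\eqref{2.4} holds. Write $g=g_2$ and $\phi=\varpi+cp_0$. The conserved density~$\phi$ depends only on site~$0$, and $A[\phi]=c[\phi]$. For integers $n,\ell\ge1$, put
$$
S_n=\sum_{|x|\le n}T^x\phi,\qquad Q_\ell=\frac{S_\ell S_{3\ell}-\E\,S_\ell S_{3\ell}}{2\ell+1}.
$$
By independence, $\|S_n\|_8\le C\sqrt n$. Hence $\|Q_\ell\|\le C$ and, by~\eqref{5.3}, $|Q_\ell|_*\le C\sqrt\ell$.

\smallskip
{\it Step~1: Almost conservation}. We claim that, for each fixed $t\ge0$,
\begin{equation}\label{2.5}
|Q_\ell\circ\Phi_{\ell t}-Q_\ell|_*=o(\sqrt\ell)\quad\mbox{as $\ell\to\infty$}.
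\end{equation}
By~\eqref{1.8}, $\xi_\ell(\phi;t,\varphi)-\xi_\ell(\phi;0,\varphi(\cdot+ct))\to0$ in~$L^2$. Taking for~$\varphi$ the indicators of $[-1,1]$ and $[-3,3]$, we find that
$$
\ell^{-1/2}\bigl(S_n\circ\Phi_{\ell t}-T^{-\lfloor c\ell t\rfloor}S_n\bigr)\to0\quad\mbox{for $n=\ell$ and $n=3\ell$}.
$$
The convergence holds in~$L^2$, and so in~$L^4$ by the bound in~$L^8$. Therefore $F_\ell=Q_\ell\circ\Phi_{\ell t}-T^{-\lfloor c\ell t\rfloor}Q_\ell$ tends to zero in~$L^2$. The left-hand side of~\eqref{2.5} equals~$|F_\ell|_*$. Apply~\eqref{5.3} with $n=\lceil(4+v_0t+ct)\ell\rceil$. The first term is $o(\sqrt\ell)$, and the series is exponentially small in~$\ell$ by~\eqref{5.2} with $\rho=4$.

\smallskip
{\it Step~2: Overlap with the heat current}. Let $\delta=(2v_0)^{-1}$. We claim that
\begin{equation}\label{2.6}
\lla g(s,0),Q_\ell\rra=2c^3\beta^{-2}+o(1)\quad\mbox{uniformly in $0\le s\le\delta\ell$}.
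\end{equation}
If a centred function~$F$ depends only on the sites in $[-\ell,\ell]$, then $\E\,(F\,T^y\phi\,T^z\phi)$ vanishes unless $|y|,|z|\le\ell$. Each such pair $(y,z)$ occurs in exactly $2\ell+1$ translates of the double sum $S_\ell S_{3\ell}$. Thus $\lla F,Q_\ell\rra=\E\,FS_\ell^2$. Taking $F=\E_\ell g(s,0)$ and using~\eqref{5.2}, \eqref{5.3}, and stationarity, we get
$$
\lla g(s,0),Q_\ell\rra=\E\,g(s,0)S_\ell^2+o(1)=\E\,g\,(S_\ell+D)^2+o(1),
$$
where $D=(T^{-\ell}-T^{\ell+1})\JJ_\phi(-s)$ by~\eqref{1.2}. Let~$D'$ be the conditional expectation of~$D$ given the sites with $|x|\ge2$. By~\eqref{5.2}, the norm $\|D-D'\|_4$ is exponentially small in~$\ell$, so we may replace~$D$ by~$D'$. Both~$g$ and~$D'$ are centred, and~$g$ depends only on the sites $-1$ and~$0$. Hence $\E\,gD'^2=\E\,gS_\ell D'=0$. The remaining term is
$$
\E\,gS_\ell^2=2\,\E(p_0\phi)\,\E(\varsigma\phi)=2c^3\beta^{-2}.
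$$

{\it Step~3: Contradiction}. Put $G(t)=\int_0^tg(s,0)\,\dd s$. For $0\le t\le\lambda^{-1}$, the integrand in~\eqref{1.4} is at most $5/(\lambda^2+z^2)$. Along our sequence, we thus have $|G(t)|_*^2\le C/\lambda$ for these~$t$. Fix an integer $N\ge1$ and take $\ell=\lfloor(N\delta\lambda)^{-1}\rfloor$. By~\eqref{2.5} and~\eqref{2.6},
$$
\lla G(N\delta\ell),Q_\ell\rra=\sum_{n=0}^{N-1}\lla G(\delta\ell),Q_\ell\circ\Phi_{-n\delta\ell}\rra=2c^3\beta^{-2}N\delta\ell+o(\ell).
$$
By the Cauchy--Schwarz inequality, the left-hand side is at most $C\sqrt N\,\ell$, with~$C$ independent of~$N$. Dividing by~$\ell$ and letting $\lambda\to0$, we obtain $2c^3\beta^{-2}\delta N\le C\sqrt N$. This fails for large~$N$.
\end{proof}

\section{Observation through a rough noise}
\label{s3}
In this section and the next one, Conditions~(A) and~(B) are in force.

\subsection{The filtration}
\label{s3.1}
We enlarge the probability space by standard Gaussian vectors $\eta_n(t,x)\in\R^d$, indexed by $(t,x)\in\Z^2$ and integers $n\ge0$, which are independent of each other and of~$\omega$. The operators~$T$ and $Ug=g\circ\Phi_1$ extend to the enlarged space by shifting the indices~$x$ and~$t$ of~$\eta$ by one. They are commuting unitary operators in the complex space~$L^2$. The spatial shift is ergodic, since it acts on an i.i.d.\;sequence.

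Define the noisy observations
\begin{equation}\label{3.1}
Y_n(t,x)=e^{\gamma n/2}u(t,x)+\eta_n(t,x),
\end{equation}
where~$\gamma$ is taken from~(B). The index~$n$ measures the precision. Fix an integer $w>v_0$ and, for $y\in\Z$, put
$$
\Gamma_y=\{(t,x,n):x\ge y+w|t|+n\},\qquad \GG_y=\sigma\bigl(Y_n(t,x):(t,x,n)\in\Gamma_y\bigr).
$$
The $\sigma$-algebras~$\GG_y$ decrease as~$y$ grows. Since $TY_n(t,x)=Y_n(t,x+1)$ and $UY_n(t,x)=Y_n(t+1,x)$, we have
\begin{equation}\label{3.2}
TL^2(\GG_y)=L^2(\GG_{y+1}),\qquad U^{\pm1}L^2(\GG_y)\subset L^2(\GG_{y-w}).
\end{equation}
The second relation is the exact finite speed of propagation, and it holds by construction. The point is that observables are still localised with respect to~$\GG_y$.

\begin{proposition}\label{p3.1}
For any observable~$g$ there is $C>0$ such that
\begin{equation}\label{3.3}
\|g-\E(g\,|\,\GG_{-y})\|+\|\E(g\,|\,\GG_y)\|\le Ce^{-\gamma y/3}\quad\mbox{for $y\ge0$}.
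\end{equation}
\end{proposition}

\begin{proof}
{\it Step~1: The first term}. Write $g=G(\omega_{-a},\dots,\omega_a)$ and replace each~$\omega_x$ by $e^{-\gamma n/2}Y_n(0,x)=\omega_x+e^{-\gamma n/2}\eta_n(0,x)$. The result is $\GG_{-a-n}$-measurable. By Definition~\ref{d1.1} and~(A), its distance from~$g$ in~$L^2$ is at most $Ce^{-\gamma n/2}$.

\smallskip
{\it Step~2: A Cameron--Martin shift}. Let $y\ge0$, and let $u'(t,x)$ be the conditional expectation of $u(t,x)$ given $(\omega_z,z\ge0)$. Inequality~\eqref{1.1}, shifted by~$x$, gives
$$
\|u(t,x)-u'(t,x)\|\le Ce^{-\gamma(x-v_0|t|)}\quad\mbox{for $x\ge0$}.
$$
Let~$Y$ be the family~\eqref{3.1} restricted to~$\Gamma_y$, and let~$Y'$ be the same family with~$u'$ in place of~$u$. The difference $\Delta=Y-Y'$ depends only on~$\omega$, and
\begin{align*}
\E\,|\Delta|_{l^2}^2&\le C\sum_{t\in\Z}\,\sum_{n\ge0}\,\sum_{x\ge y+w|t|+n}e^{\gamma n-2\gamma(x-v_0|t|)}\\
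&\le Ce^{-2\gamma y}\sum_{t\in\Z}\sum_{n\ge0}e^{-\gamma n-2\gamma(w-v_0)|t|}\le Ce^{-2\gamma y}.
\end{align*}
Thus~$\Delta$ belongs almost surely to~$l^2$, the Cameron--Martin space of~$\eta$. By~\eqref{5.4}, any measurable function~$\psi$ with $|\psi|\le1$ satisfies
\begin{equation}\label{3.4}
\bigl|\E\bigl(\psi(Y)-\psi(Y')\,|\,\omega\bigr)\bigr|\le|\Delta|_{l^2}.
\end{equation}

{\it Step~3: The second term}. After a shift, which only changes~$C$, we may assume that~$g$ depends on $(\omega_z,z<0)$. Then~$g$ is centred and independent of~$Y'$. Let $h=\E(g\,|\,\GG_y)$, and choose~$\psi$ so that $\psi(Y)$ is the sign of~$h$. By~\eqref{3.4},
$$
\|h\|_1=\E\,g\,\psi(Y)=\E\,g\bigl(\psi(Y)-\psi(Y')\bigr)\le\E\bigl(|g|\,|\Delta|_{l^2}\bigr)\le Ce^{-\gamma y}.
$$
It remains to use the inequalities $\|h\|\le\|h\|_1^{1/3}\|h\|_4^{2/3}$ and $\|h\|_4\le\|g\|_4$.
\end{proof}

\subsection{Martingale decomposition of the dynamics}
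\label{s3.2}
Let $\HH=L^2(\GG_0)\ominus L^2(\GG_1)$. The spaces $T^y\HH=L^2(\GG_y)\ominus L^2(\GG_{y+1})$ are mutually orthogonal, and we set $\KK=\bigoplus_{y\in\Z}T^y\HH$. Every $F\in\KK$ is centred and has a unique expansion $F=\sum_yT^yF_y$ with $F_y\in\HH$. The transform
$$
\hat F(k)=\sum_{y\in\Z}e^{-iky}F_y
$$
is a unitary mapping of~$\KK$ onto $L^2([-\pi,\pi],\frac{\dd k}{2\pi};\HH)$, and it turns~$T$ into multiplication by~$e^{-ik}$.

Let~$\KK_0$ consist of those $F\in\KK$ for which $\|F_y\|$ decays exponentially in~$|y|$. Their transforms are smooth. By Proposition~\ref{p3.1}, every observable belongs to~$\KK_0$. If $F,F'\in\KK_0$ are quasi-local, then
\begin{equation}\label{3.5}
\lla F,F'\rra=\sum_{x,y\in\Z}(F_y,F'_{y-x})=\bigl(\hat F(0),\widehat{F'}(0)\bigr).
\end{equation}

\begin{lemma}\label{l3.2}
The space~$\KK$ is invariant under~$U^{\pm1}$. There are bounded operators~$U_y$ in~$\HH$, commuting with complex conjugation, such that
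\begin{equation}\label{3.6}
\widehat{UF}(k)=U(k)\hat F(k),\qquad U(k)=\sum_{|y|\le w}e^{-iky}U_y .
\end{equation}
The operator $U(k)$ is unitary for every $k\in\R$, and $U\KK_0\subset\KK_0$.
\end{lemma}

\begin{proof}
Let $h\in\HH$. By~\eqref{3.2}, we have $U^{\pm1}h\in L^2(\GG_{-w})$. If $F\in L^2(\GG_{w+1})$, then $U^{\mp1}F\in L^2(\GG_1)$, so that $(U^{\pm1}h,F)=0$. Hence $U^{\pm1}\HH\subset\bigoplus_{|y|\le w}T^y\HH$. Put $U_yh=(Uh)_y$. Since~$U$ commutes with~$T$, we obtain the invariance of~$\KK$ and~$\KK_0$ and relation~\eqref{3.6}. The operator~$U$ is unitary in~$\KK$. Therefore $U(k)^*U(k)=U(k)U(k)^*=I$ for almost every~$k$, and by continuity for all~$k$.
\end{proof}

\section{Euler limit and Brownian motion}
\label{s4}

\subsection{The velocity operator}
\label{s4.1}
Differentiating the identity $U(k)^*U(k)=I$, we see that the bounded operator
$$
B=-i\,U(0)^*\,\partial_kU(0)=-U(0)^*\sum_{|y|\le w}yU_y
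$$
is self-adjoint. In the operator norm,
\begin{equation}\label{4.1}
U(k)=U(0)(I+ikB)+O(k^2).
\end{equation}
Let $\QQ=\ker(U(0)-I)$, let~$\Pi$ be the orthogonal projection of~$\HH$ onto~$\QQ$, and let $A=\Pi B|_\QQ$. Then~$A$ is bounded and self-adjoint, and it commutes with complex conjugation. The Hilbert space in Theorem~\ref{t1.2} will be the set of real elements of~$\QQ$.

\begin{lemma}\label{l4.1}
For any $h\in\QQ$ and $M>0$,
$$
\max_{0\le n\le M/|k|}\|U(k)^nh-e^{iknA}h\|\to0\quad\mbox{as $k\to0$}.
$$
\end{lemma}

\begin{proof}
For $0\le j\le M/|k|$, the vectors $h_j=e^{ikjA}h$ lie in the compact set $\{e^{isA}h:|s|\le M\}\subset\QQ$. Define $R=U(0)B-A:\QQ\to\HH$. Since $\Pi U(0)=\Pi$, we have $\Pi R=0$. By~\eqref{4.1}, $U(k)h_j-h_{j+1}=ikRh_j+O(k^2)$, whence
\begin{equation}\label{4.2}
U(k)^nh-h_n=ik\sum_{j=0}^{n-1}U(k)^{n-1-j}Rh_j+O(M|k|).
\end{equation}
By von Neumann's ergodic theorem, the averages $\Pi_N=N^{-1}\sum_{m=0}^{N-1}U(0)^m$ converge to~$\Pi$ strongly, and thus uniformly on compact sets. Given $\e>0$, we can therefore choose~$N$, independent of~$k$ and~$j$, so that $\|\Pi_NRh_j\|\le\e$. Write $I-\Pi_N=(I-U(0))L_N$, where~$L_N$ is a polynomial in~$U(0)$, and put $g_j=L_NRh_j$. Then
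$$
Rh_j=\Pi_NRh_j+\bigl(U(k)-U(0)\bigr)g_j+(g_j-g_{j+1})+\bigl(g_{j+1}-U(k)g_j\bigr).
$$
The second and third terms have norms at most $C_N|k|$. In the sum in~\eqref{4.2}, the last term telescopes to $g_n-U(k)^ng_0$, whose norm is at most~$C_N$. Consequently,
$$
\|U(k)^nh-h_n\|\le M\e+C_N(1+M)|k|.
$$
Let first $k\to0$ and then $\e\to0$.
\end{proof}

\subsection{A central limit theorem}
\label{s4.2}
For $\ell>0$, define an isometry $\RR_\ell:\KK\to L^2(\R,\frac{\dd\alpha}{2\pi};\HH)$ by
$$
(\RR_\ell F)(\alpha)=\ell^{-1/2}\hat F(\alpha/\ell)\,I_{\{|\alpha|\le\pi\ell\}}.
$$
For a test function~$\varphi$, put $\hat\varphi_\ell(\alpha)=I_{\{|\alpha|\le\pi\ell\}}\,\ell^{-1}\sum_x\varphi(x/\ell)e^{-i\alpha x/\ell}$. The convergence of Riemann sums shows that $\hat\varphi_\ell\to\hat\varphi$ pointwise and, by Parseval's identity, that the $L^2$ norms converge. Hence
\begin{equation}\label{4.3}
\hat\varphi_\ell\to\hat\varphi\quad\mbox{in $L^2(\R)$}.
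\end{equation}

\begin{lemma}\label{l4.2}
Let $F_\ell\in\KK$ be real random variables such that $\RR_\ell F_\ell\to\Psi$ in norm as $\ell\to\infty$. Then~$F_\ell$ converges in law to a centred Gaussian variable with variance~$\|\Psi\|^2$.
\end{lemma}

\begin{proof}
Fix $\e>0$ and choose a compactly supported step function $\chi:\R\to\HH$ with $\|\hat\chi-\Psi\|\le\e$. By~\eqref{4.3}, the random variables $G_\ell=\ell^{-1/2}\sum_xT^x\chi(x/\ell)$ satisfy $\RR_\ell G_\ell\to\hat\chi$. Since~$\RR_\ell$ is an isometry and~$F_\ell$ is real,
\begin{equation}\label{4.4}
\limsup_{\ell\to\infty}\|F_\ell-\Re G_\ell\|\le\e .
\end{equation}
The summand $X_{\ell,x}=\ell^{-1/2}T^x\Re\chi(x/\ell)$ is $\GG_x$-measurable, and $\E(X_{\ell,x}\,|\,\GG_{x+1})=0$. Read in the order of decreasing~$x$, these summands form a martingale difference array. The function~$\chi$ takes finitely many values, so the ergodic theorem gives
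$$
\sum_xX_{\ell,x}^2\to s^2:=\int_\R\|\Re\chi(x)\|^2\dd x\quad\mbox{in $L^1$}.
$$
Moreover, $\E\max_xX_{\ell,x}^2\to0$, because the variables $\ell X_{\ell,x}^2$ are uniformly integrable and only $O(\ell)$ of them are non-zero. By McLeish's theorem (Section~\ref{s5.3}), $\Re G_\ell$ converges in law to a centred Gaussian variable with variance~$s^2$. We have $\|F_\ell\|\to\|\Psi\|$ and $\|\Re G_\ell\|\to s$, so~\eqref{4.4} also gives $|s-\|\Psi\||\le\e$. Since~$\e$ is arbitrary, the lemma follows.
\end{proof}

The hypothesis of Lemma~\ref{l4.2} is preserved under real linear combinations. Hence finitely many families satisfying it converge jointly to a Gaussian vector. Their covariances converge to the scalar products of the limits~$\Psi$.

\subsection{Proof of Theorem~\ref{t1.2}}
\label{s4.3}
{\it Step~1: Conserved densities give fixed vectors}. Let~$f$ be a conserved density, and put $[f]=\hat f(0)$ and $J=\JJ_f(1)$. By~\eqref{1.2},
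$$
(I-T)J=Uf-f=:F\in\KK_0 .
$$
The space~$\KK$ and its orthogonal complement are invariant under~$T$. Hence the component of~$J$ orthogonal to~$\KK$ is $T$-invariant. It is constant by ergodicity, and it is centred, so it vanishes. Thus $J\in\KK$, and $J_y-J_{y-1}=F_y$. Since $J_y\to0$ as $|y|\to\infty$, we obtain
$$
\sum_{y\in\Z}F_y=0,\qquad J_y=\sum_{z\le y}F_z=-\sum_{z>y}F_z .
$$
The first relation says that $(U(0)-I)[f]=0$, that is, $[f]\in\QQ$. The second shows that $J\in\KK_0$. Now differentiate the identity
\begin{equation}\label{4.5}
(U(k)-I)\hat f(k)=(1-e^{-ik})\hat J(k)
\end{equation}
at $k=0$ and apply~$\Pi$. Using~\eqref{4.1} and $\Pi U(0)=\Pi$, we get
\begin{equation}\label{4.6}
A[f]=\Pi\hat J(0).
\end{equation}

{\it Step~2: Proof of~{\rm(i)}}. The first relation in~\eqref{1.6} is~\eqref{3.5}. If~$g$ is a conserved density, then~\eqref{1.2} implies that $|g(s,0)-g|_*=0$ for all~$s$. Together with~\eqref{4.6} and~\eqref{3.5}, this gives
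$$
(A[f],[g])=\lla J,g\rra=\int_0^1\lla j_f,g(-s,0)\rra\,\dd s=\lla j_f,g\rra .
$$
For an integer $n\ge1$, we have $\JJ_f(n)=\sum_{m=0}^{n-1}U^mJ$. Therefore
$$
\frac1n\Bigl|\int_0^n(j_f-g)(s,0)\,\dd s\Bigr|_*=\bigl|n^{-1}\JJ_f(n)-g\bigr|_*=\bigl\|\Pi_n\hat J(0)-[g]\bigr\|,
$$
where~$\Pi_n$ is the ergodic average from the proof of Lemma~\ref{l4.1}. Letting $n\to\infty$ and using~\eqref{4.6}, we obtain~\eqref{1.7}.

\smallskip
{\it Step~3: Proof of~{\rm(ii)}}. Let $n=\lfloor\ell t\rfloor$ and $F_\ell=\ell^{-1/2}\sum_x\varphi(x/\ell)T^xU^nf$. By~\eqref{1.2} and summation by parts, $\|\xi_\ell(f;t,\varphi)-F_\ell\|$ is at most $\ell^{-1/2}\|j_f\|$ times the total variation of~$\varphi$. It thus suffices to consider~$F_\ell$. We have
$$
(\RR_\ell F_\ell)(\alpha)=\hat\varphi_\ell(\alpha)\,U(\alpha/\ell)^n\hat f(\alpha/\ell).
$$
The vectors $U(\alpha/\ell)^n\hat f(\alpha/\ell)$ are uniformly bounded. By the continuity of~$\hat f$ and Lemma~\ref{l4.1},
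\begin{equation}\label{4.7}
U(\alpha/\ell)^n\hat f(\alpha/\ell)\to e^{i\alpha tA}[f]\quad\mbox{for every $\alpha\in\R$}.
\end{equation}
By~\eqref{4.3} and dominated convergence, $\RR_\ell F_\ell$ converges in norm to $\hat\varphi(\alpha)e^{i\alpha tA}[f]$. This is the Fourier transform of the function $x\mapsto\varphi(x+tA)[f]$. Lemma~\ref{l4.2} and Plancherel's theorem complete the proof.\qed

\subsection{Proof of Theorem~\ref{t1.3}}
\label{s4.4}
{\it Step~1: Finite-dimensional distributions}. Fix $t\ge0$ and let $n=\lfloor\ell t\rfloor$. Since $\|\JJ_f(\ell t)-\JJ_f(n)\|\le\|j_f\|$, it suffices to consider $F_\ell=\ell^{-1/2}\JJ_f(n)$. For $0<|\alpha|\le\pi\ell$ and $k=\alpha/\ell$, relation~\eqref{4.5} gives
$$
(\RR_\ell F_\ell)(\alpha)=\frac1\ell\sum_{m=0}^{n-1}U(k)^m\hat J(k)=\frac{(U(k)^n-I)\hat f(k)}{\ell\,(1-e^{-ik})}.
$$
The first expression is bounded in norm by~$Ct$, and the second by~$C/|\alpha|$. By~\eqref{4.7} and dominated convergence, $\RR_\ell F_\ell$ converges in norm to
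$$
\Psi_{f,t}(\alpha)=\frac{e^{i\alpha tA}-I}{i\alpha}\,[f].
$$
The scalar function $(e^{i\alpha tv}-1)/i\alpha$ is the Fourier transform of $I_{[-tv,0]}$ if $v\ge0$, and of $-I_{[0,-tv]}$ if $v<0$. The spectral theorem and Plancherel's theorem therefore yield
$$
(\Psi_{f,t},\Psi_{g,s})=\min(s,t)\,\bigl(|A|[f],[g]\bigr).
$$
By Lemma~\ref{l4.2}, the finite-dimensional distributions converge to those of the Brownian motion with covariance~\eqref{1.9}.

\smallskip
{\it Step~2: Tightness and moments}. By~\eqref{1.2}, for any $x\ge1$ we have
$$
\JJ_f(t)=\int_0^tj_f(s,x)\,\dd s+\sum_{y=0}^{x-1}\bigl(f(t,y)-f(0,y)\bigr).
$$
Average this identity over $x=1,\dots,n$. At any fixed time, the translates of an observable form a centred, stationary, finitely dependent sequence. By Rosenthal's inequality, the sum of at most~$n$ consecutive translates has $L^\rho$ norm at most $C_\rho\sqrt n$, for any $\rho\in[2,\infty)$. Hence
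$$
\|\JJ_f(t)\|_\rho\le C_\rho\bigl(tn^{-1/2}+n^{1/2}\bigr).
$$
For $t\ge1$, take $n=\lceil t\rceil$. For $t\le1$, use $\|\JJ_f(t)\|_\rho\le t\|j_f\|_\rho$. The increments of~$\JJ_f$ are stationary, so we conclude that
$$
\ell^{-1/2}\|\JJ_f(\ell t)-\JJ_f(\ell s)\|_\rho\le C_\rho|t-s|^{1/2}\quad\mbox{for all $\ell>0$ and $s,t\ge0$}.
$$
Tightness follows from Kolmogorov's criterion with $\rho=4$. The same bound gives the uniform integrability of all powers, and thus the convergence of moments.\qed

\section{Appendix}
\label{s5}

\subsection{The flow and its light cone}
\label{s5.1}
The following facts are standard; compare~\cite{LLL,MPPT}. We prove them for~\eqref{2.3}, which contains~\eqref{0.1} as a particular case.

\begin{proposition}\label{p5.1}
Under the hypotheses of Section~\ref{s2.2}, system~\eqref{2.3} defines a flow satisfying~{\rm(A)} and~{\rm(B)}.
\end{proposition}

\begin{proof}
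The moments of~$\nu$ are finite by the lower bound on~$V$. The sequences with $\sum_xe^{-|x|}(|r_x|^2+|p_x|^2)<\infty$ form a shift-invariant Hilbert space of full measure. The right-hand side of~\eqref{2.3} is globally Lipschitz on this space, uniformly in the masses. It therefore generates a measurable flow commuting with~$\theta$. Gronwall's inequality and the shift invariance of~$\IP$ give $\|u(t,x)\|\le Ce^{C|t|}$.

Let~$u'$ be another random trajectory that has the same masses and initial values as~$u$ for $|x|\le n$ and satisfies~\eqref{2.3} for $|x|<n$. Put $\delta_x(t)=\|u(t,x)-u'(t,x)\|$. There is $L>0$, depending only on the bounds for the Hessian and the masses, such that
$$
\delta_x(t)\le L\,\Bigl|\int_0^t\max_{|y-x|\le1}\delta_y(s)\,\dd s\Bigr|\quad\mbox{for $|x|<n$}.
$$
Iteration gives
\begin{equation}\label{5.1}
\delta_x(t)\le\frac{(L|t|)^{n-|x|}}{(n-|x|)!}\,\sup\{\delta_y(s):|y|\le n,\ |s|\le|t|\}.
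\end{equation}

First let~$u'$ solve the system on $[-n,n]$ with periodic boundary conditions. For fixed masses, that system preserves the Lebesgue measure, the total energy, and the total stretch. Hence it preserves $\nu^{\otimes(2n+1)}$. By~\eqref{5.1}, $u'(t,x)\to u(t,x)$ in~$L^2$ as $n\to\infty$. Thus~$\Phi_t$ preserves~$\IP$.

Next let~$u'$ solve the infinite system with the data outside $[-n,n]$ resampled independently. Both trajectories are stationary, so the supremum in~\eqref{5.1} is bounded by a constant. Since $\E(u'(t,0)\,|\,\omega)=\E_nu(t,0)$, we get
$$
\|u(t,0)-\E_nu(t,0)\|\le\delta_0(t)\le C\frac{(L|t|)^n}{n!}\le Ce^{eL|t|-n}.
$$
This is~\eqref{1.1} with $\gamma=1$ and $v_0=eL$.
\end{proof}

\subsection{Quasi-local functions}
\label{s5.2}
\begin{lemma}\label{l5.2}
Suppose that~{\rm(A)} and~{\rm(B)} hold. For any observable~$g$ and any $\rho\in[2,\infty)$, there are $C,\gamma'>0$ such that
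\begin{equation}\label{5.2}
\|g(t,0)-\E_ng(t,0)\|_\rho\le Ce^{-\gamma'(n-v_0|t|)}\quad\mbox{for $t\in\R$, $n\ge0$}.
\end{equation}
For quasi-local functions, the series~\eqref{1.3} converges absolutely and defines a non-negative form, and
\begin{equation}\label{5.3}
|F|_*\le\sqrt{4n+1}\,\|\E_nF\|+\sum_{m\ge n}\sqrt{4m+5}\,\|F-\E_mF\|\quad\mbox{for $n\ge0$}.
\end{equation}
\end{lemma}

\begin{proof}
Write $g(t,0)=G(X)$ with $X=(u(t,x),|x|\le a)$. By~(B), we have $\|X-\E_nX\|\le Ce^{-\gamma(n-v_0|t|)}$. By~(A), all moments of~$X$ and~$\E_nX$ are bounded uniformly in~$t$ and~$n$. Interpolation and H\"older's inequality now bound $\|G(X)-G(\E_nX)\|_\rho$ by the right-hand side of~\eqref{5.2}. The left-hand side is at most twice this norm.

If $2n<|x|$, then $\E_nF$ and $T^x\E_nF'$ are independent and centred. Hence the terms of~\eqref{1.3} decay exponentially, and
$$
|F|_*^2=\lim_{N\to\infty}\frac1N\Bigl\|\sum_{x=1}^NT^xF\Bigr\|^2\ge0.
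$$
If $F=\E_nF$, the expression under the limit is at most $(4n+1)\|F\|^2$ for every~$N$. Applying this to each term of $F=\E_nF+\sum_{m\ge n}(\E_{m+1}F-\E_mF)$ and using the triangle inequality, we obtain~\eqref{5.3}.
\end{proof}

\subsection{Two classical results}
\label{s5.3}
{\bf Shifts of a Gaussian measure.} Let~$\eta$ be a countable family of independent standard Gaussian variables, and let $b,b'$ be deterministic sequences with $b-b'\in l^2$. By the Cameron--Martin theorem~\cite[Section~2.4]{Bog}, the laws of $b+\eta$ and $b'+\eta$ are equivalent, with relative entropy $\frac12|b-b'|_{l^2}^2$. Pinsker's inequality then gives
\begin{equation}\label{5.4}
|\E\,\psi(b+\eta)-\E\,\psi(b'+\eta)|\le|b-b'|_{l^2}
\end{equation}
for every measurable~$\psi$ with $|\psi|\le1$.

\medskip\noindent
{\bf McLeish's theorem}~\cite[Theorem~2.3]{McL}. For each~$\ell$, let $(X_{\ell,j})_j$ be a finite sequence of real martingale differences. If $\E\max_jX_{\ell,j}^2\to0$ and $\sum_jX_{\ell,j}^2$ converges in probability to a constant~$s^2$, then $\sum_jX_{\ell,j}$ converges in law to a centred Gaussian variable with variance~$s^2$.

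\end{document}
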